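\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[all]{xy}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\Dc}{\mathcal{D}_{\mathrm{coh}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
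\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\QC}{QC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{A smooth compactification of coherent $\mathcal D$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Drinfeld's conjecture that the derived category of coherent $\D$-modules on a separated scheme of finite type in characteristic zero has a smooth categorical compactification. More precisely, we show that it is the Verdier quotient of the derived category of a smooth projective variety by a single object. The proof rests on descent along proper pushforwards and on a general criterion: a homotopically finitely presented dg category has a smooth compactification if and only if the class of its diagonal is induced from smooth and proper categories. The criterion also shows that the existence of a geometric realization, in the sense of Orlov, depends only on the noncommutative motive, and that every smooth and proper noncommutative variety finite over its center has one.
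\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a separated scheme of finite type over a field $k$ of characteristic zero. By a theorem of Efimov~\cite{Ef1}, the bounded derived category of coherent sheaves on $X$ is the quotient of the derived category of a smooth projective variety by a single object, however singular $X$ may be. Drinfeld proposed that coherent $\D$-modules should also be such a quotient of a smooth and proper category, and this is recorded as a conjecture in the introduction of~\cite{Ef1}. In this paper we prove the conjecture, for schemes and more generally for open substacks of proper Deligne--Mumford stacks.

Our starting point is the descent theory of Ben-Zvi, Nadler and Preygel~\cite{BNP}. To find the trace of the affine Hecke category, they present a small category of sheaves as a colimit along proper pushforwards. They check the presentation on ind-completions, where it becomes a limit along right adjoints and follows from base-change and conservativity. We use this device in two ways. Applied to a resolution of singularities, it reduces a finiteness property of $\D$-modules to the smooth case. Applied to categories built by adjoining morphisms and homotopies, it gives a necessary and sufficient condition for a compactification to exist.

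We describe the general criterion first, then its applications, and then its relation to earlier work.

\subsection{Compactifications}

A dg category is \emph{proper} if its $\Hom$-complexes have finite-dimensional total cohomology, and \emph{smooth} if its diagonal bimodule is perfect. Following Orlov~\cite{Or}, it is \emph{geometric} if it is an admissible subcategory of $\Perf(Y)$ for a smooth projective variety $Y$. Geometric categories are smooth and proper.

\begin{defn}[\cite{Ef1}]
A \emph{smooth compactification} of a category $A$ is a functor $q\colon C\to A$ from a smooth and proper category which identifies $A$ with the idempotent completion of the quotient of $C$ by a single object.
\end{defn}

\begin{example}
If $U$ is open in a smooth projective variety $Y$, then restriction $\Perf(Y)\to\Perf(U)$ is a smooth compactification.
\end{example}

\begin{conjecture}[Drinfeld, see \cite{Ef1}]\label{conj}
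For any separated scheme $X$ of finite type over $k$, the bounded derived dg category of coherent $\D$-modules on $X$ has a smooth compactification.
\end{conjecture}

\subsection{The class of the diagonal}

A category with a smooth compactification is \emph{homotopically finitely presented} in the sense of To\"en--Vaqui\'e~\cite{TV}; we will just say \emph{finitely presented}. This weaker property is the one suited to descent, since it is stable under finite colimits. However, Efimov~\cite{Ef2} found a finitely presented category with no smooth compactification. Our first theorem identifies the missing condition.

Let $\fS$ denote either the class of all smooth and proper categories or the class of geometric categories.

\begin{theorem}\label{thm:criterion}
The following conditions on a category $A$ are equivalent.
\begin{enumerate}
\item There is a smooth compactification $C\to A$ with $C\in\fS$.
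\item The category $A$ is finitely presented, and there are functors $C_1\to A$ and $C_2\to A$ with $C_1,C_2\in\fS$ such that the class of the diagonal bimodule lies in the image of
\[
K_0(C_1^{\op}\otimes C_2)\longrightarrow K_0(A^{\op}\otimes A).
\]
\end{enumerate}
\end{theorem}

The two halves of the second condition can be checked separately: the first by descent, and the second by d\'evissage. In particular, one never has to compactify a diagram of categories compatibly.

\subsection{Application to $\D$-modules}

Write $\D(X)$ for the cocomplete dg category of $\D$-modules on $X$, and $\Dc(X)$ for the subcategory of bounded complexes with coherent cohomology. The following is our main result.

\begin{theorem}\label{thm:main}
Let $X$ be an open substack of a proper Deligne--Mumford stack over $k$. There are a smooth projective variety $Y$, an object $E\in\Perf(Y)$, and a dg functor
\[
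\Perf(Y)\longrightarrow \Dc(X)
\]
which identifies $\Dc(X)$ with the Verdier quotient of $\Perf(Y)$ by the thick subcategory generated by $E$. No idempotent completion is needed.
\end{theorem}

By Nagata's theorem, every separated scheme of finite type satisfies the hypothesis.

\begin{corollary}
Conjecture~\ref{conj} holds. Moreover, $\Dc(X)$ is finitely presented and smooth, and $\D(X)$ is equivalent to the right orthogonal of one perfect complex in $\QC(Y)$.
\end{corollary}

\begin{remark}
We make no claim about stacks with infinite stabilizers. There, compact and coherent $\D$-modules may differ, and the statement fails for the former. For instance, the compact objects of $\D(B\mathbb G_m)$ are the perfect modules over an exterior algebra on one generator, which is not smooth.
\end{remark}

\subsection{Application to geometric realizations}

Orlov~\cite{Or} asked whether every smooth and proper category is geometric. Theorem~\ref{thm:criterion} turns this into a question about Grothendieck groups, which we can answer for algebras finite over their centers.

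\begin{theorem}\label{thm:geometric}
\begin{enumerate}
\item A smooth and proper category is geometric if and only if its integral noncommutative Chow motive is a direct summand of that of a smooth projective variety.
\item Let $X$ be a proper scheme over $k$ and $\A$ a coherent sheaf of $\cO_X$-algebras. If the category $\Perf(X,\A)$ of perfect $\A$-modules is smooth, then it is geometric.
\end{enumerate}
\end{theorem}

\subsection{Earlier work}

Efimov's theorem for coherent sheaves uses the categorical resolutions of Kuznetsov--Lunts~\cite{KL} and Orlov's theorem on gluing~\cite{Or}. We use the latter as well. In~\cite{Ef1}, Efimov also announced a proof that $\Dc(X)$ is finitely presented. We have not seen that proof and do not use it.

The closest predecessor of Theorem~\ref{thm:criterion} is Efimov's analogue of Wall's finiteness obstruction~\cite{Ef3}. It treats the case where the class of the diagonal is a sum of exterior products, and the compactification has a full exceptional collection. The idea that this class is the only obstruction is his. Our argument adapts Mather's mapping torus trick~\cite{Ma} from topology.

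Proper descent for $\D$-modules is well known (see~\cite{GR}). The form we need, a colimit of small categories, follows the pattern of~\cite[Theorem 2.4.1, Corollary 2.4.2]{BNP}, with a finite diagram in place of a \v Cech nerve. For smooth proper $X$, we use the noncommutative projective bundle given by the Rees algebra of $\D_X$. This construction is familiar; see~\cite{BN} for curves.

Earlier cases of Theorem~\ref{thm:geometric}(2) include finite-dimensional algebras~\cite{Or} and Azumaya algebras on smooth projective varieties, where one uses Severi--Brauer varieties. Geometricity for smooth proper Deligne--Mumford stacks is due to Bergh--Lunts--Schn\"urer~\cite{BLS}, and we will use it.

\subsection{Standing assumptions}

The field $k$ has characteristic zero. Unless it is said to be cocomplete, a \emph{category} is a small, idempotent complete, pretriangulated dg category over $k$. Limits, colimits and tensor products are taken in the $\infty$-categorical sense. All functors are derived, and $\Hom$ denotes the complex of morphisms. Varieties need not be connected. A \emph{stack} is a separated Deligne--Mumford stack of finite type over $k$.

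\section{Gluing and cells}\label{sect:cells}

We show that three operations preserve the existence of a compactification: passing to a quotient, gluing, and attaching a cell. The last two require a condition in $K$-theory.

\subsection{Preliminaries}

\subsubsection{Ind-completions}

We write $\wh A$ for the ind-completion of $A$. A functor $F\colon A\to B$ extends to a continuous functor $F\colon\wh A\to\wh B$, which has a continuous right adjoint $F^R$.

\begin{lemma}\label{lem:colim}
A cocone of categories is a colimit diagram if and only if the ind-completions, with the right adjoints as transition functors, form a limit diagram.
\end{lemma}

\begin{proof}
Ind-completion preserves colimits and detects equivalences, and colimits of presentable categories are limits along right adjoints~\cite[\S\S5.5.3, 5.5.7]{Lu}. This is the argument of~\cite[Corollary 2.4.2]{BNP}.
\end{proof}

We write $A/\langle E\rangle$ for the idempotent completion of the Verdier quotient by the thick subcategory generated by $E$, and similarly for the quotient by any thick subcategory. If $q$ is the quotient functor, then $q^R$ is fully faithful with image the right orthogonal $E^\perp\subset\wh A$~\cite{Ne}. In particular, $qq^R\simeq\id$.

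We will often use Thomason's theorem~\cite[Theorem 2.1]{Th}: an object of such a quotient lies in the essential image of $q$ if and only if its class lies in the image of $K_0(A)$. Thus $g\oplus g[1]$ lifts to $A$ for every object $g$.

\subsubsection{Perfect functors}

Continuous functors $\wh A\to\wh B$ form the ind-completion of $A^{\op}\otimes B$, with $a\otimes b$ acting by $x\mapsto\Hom(a,x)\otimes b$. We call such a functor \emph{perfect} if it lies in $A^{\op}\otimes B$, and we set
\[
K(A,B)=K_0(A^{\op}\otimes B).
\]
The diagonal bimodule is the identity functor, so $A$ is smooth if and only if $\id_A$ is perfect.

Given $F\colon A'\to A$ and $G\colon B'\to B$, the functor $F^{\op}\otimes G$ is
\begin{equation}\label{eq:induce}
M\longmapsto G\circ M\circ F^R,
\end{equation}
as one checks on the objects $a\otimes b$. We say that $GMF^R$ is \emph{induced} from $M$. Induction preserves perfect functors and defines a map $K(A',B')\to K(A,B)$.

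Over a smooth category, a module whose values have finite-dimensional total cohomology is perfect~\cite[Lemma 2.8]{TV}. So if $A$ and $B$ are smooth and proper, the following are equivalent: $M$ is perfect; $M$ takes $A$ to $B$; all $\Hom(b,Ma)$ have finite-dimensional total cohomology.

\subsubsection{Finite presentation}

A \emph{finite cell algebra} is a dg algebra $k\langle x_1,\dots,x_m\rangle$, free as a graded algebra, with $dx_i\in k\langle x_1,\dots,x_{i-1}\rangle$. A category is \emph{finitely presented} if it is equivalent to the category of perfect modules over a homotopy retract of a finite cell algebra.

We use the following facts from~\cite[\S2]{TV} and~\cite[\S2]{Ef1}. Finitely presented categories are the compact objects in the $\infty$-category of categories, so they are closed under pushouts. They are smooth and are generated by one object. A smooth and proper category is finitely presented, and so is its quotient by one object.

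For the rest of \S\S\ref{sect:cells}--\ref{sect:criterion}, a \emph{compactification} is a smooth compactification $C\to A$ with $C\in\fS$.

\subsection{Quotients and gluing}

\begin{lemma}\label{lem:invert}
Let $q\colon C\to A$ be a compactification.
\begin{enumerate}
\item For any $g\in A$, the composite $C\to A/\langle g\rangle$ is a compactification.
\item Let $U,V\colon B\to A$ be functors from a category generated by one object, and let $\theta\colon U^R\to V^R$ be a natural transformation. Then the full subcategory of $\wh A$ on which $\theta$ is invertible is the ind-completion of $A/\langle g\rangle$ for some $g\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $A=C/\langle E\rangle$ and lift $g\oplus g[1]$ to $E'\in C$. Then $A/\langle g\rangle=C/\langle E\oplus E'\rangle$.

(2) Let $b$ generate $B$. The map $\Hom(Ub,x)\to\Hom(Vb,x)$ defined by $\theta$ comes from a morphism $Vb\to Ub$. Take $g$ to be its cone.
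\end{proof}

Let $M\colon\wh A\to\wh B$ be continuous. Consider the cocomplete category of triples
\[
(x,y,\alpha),\qquad x\in\wh A,\quad y\in\wh B,\quad \alpha\colon Mx\to y.
\]
The projections to $x$ and to $y$ are continuous and jointly conservative. They have fully faithful left adjoints $\iota_A(a)=(a,Ma,\id)$ and $\iota_B(b)=(0,b,0)$. Hence the category of triples is compactly generated.

\begin{defn}
The \emph{gluing} $\Gl(M)$ is the category of compact triples.
\end{defn}

It is generated by the images of $A$ and $B$, and
\[
\Hom(\iota_Aa,\iota_Bb)=0,\qquad \Hom(\iota_Bb,\iota_Aa)=\Hom(b,Ma).
\]
Every semiorthogonal decomposition with two components has this form. If $A,B\in\fS$ and $M$ is perfect, then $\Gl(M)\in\fS$. For smooth and proper categories this follows from~\cite[Theorem 3.24]{LS}, and for geometric categories it is~\cite[Theorem 4.15]{Or}. In particular, $\fS$ is closed under finite direct sums.

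\begin{lemma}\label{lem:glue}
Let $q\colon C\to A$ and $q'\colon C'\to B$ be compactifications, and let $M\colon\wh A\to\wh B$ be a perfect functor whose class is induced from $K(C,C')$. Then $\Gl(M)$ has a compactification through which both $\iota_Aq$ and $\iota_Bq'$ factor.
\end{lemma}

\begin{proof}
The functor $C^{\op}\otimes C'\to A^{\op}\otimes B$ is a quotient functor. By Thomason's theorem, $M\simeq q'M'q^R$ for a perfect functor $M'\colon\wh C\to\wh{C'}$. We have $\Gl(M')\in\fS$.

Write $A=C/\langle E\rangle$ and $B=C'/\langle E'\rangle$. A triple for $M'$ is right orthogonal to $\iota_CE\oplus\iota_{C'}E'$ exactly when it has the form
\[
(q^Rx,\ q'^Ry,\ M'q^Rx\to q'^Ry).
\]
By adjunction, the last entry is the same as a morphism $Mx\to y$. Thus
\[
\Gl(M)\simeq\Gl(M')/\langle\iota_CE\oplus\iota_{C'}E'\rangle.
\]
The composite $C\to\Gl(M')\to\Gl(M)$ has right adjoint $(x,y,\alpha)\mapsto q^Rx$, so it is $\iota_Aq$. The same holds for $C'$.
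\end{proof}

\subsection{Attaching cells}

Let $N\colon\wh B\to\wh B$ be continuous, and let $\varphi\colon N\to\id$ be a natural transformation. Consider the cocomplete category of pairs consisting of an object $x\in\wh B$ and a nullhomotopy of $\varphi_x\colon Nx\to x$. We write $B\langle\varphi\rangle$ for its compact objects, and $j$ for the left adjoint of the functor which forgets the nullhomotopy.

\begin{prop}\label{prop:cell}
Let $q\colon C\to B$ be a compactification. Suppose $N$ is perfect and its class is induced from $K(C,C)$. Then the category of pairs is the ind-completion of $B\langle\varphi\rangle$, the functor $j$ takes $B$ to $B\langle\varphi\rangle$, and $B\langle\varphi\rangle$ has a compactification through which $jq$ factors.
\end{prop}

\begin{proof}
Let $\eta\colon\id\to M$ be the cone of $\varphi$. The functor $\id_B\simeq qq^R$ is induced from the perfect functor $\id_C$. So $M$ is perfect, and its class is induced from $K(C,C)$. Thus Lemma~\ref{lem:glue} applies to $\Gl(M)$.

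A nullhomotopy of $\varphi_x$ is the same as a morphism $\alpha\colon Mx\to x$ with a homotopy $\alpha\eta_x\simeq\id_x$. Therefore the category of pairs is the full subcategory of triples $(x,y,\alpha\colon Mx\to y)$ for which $\alpha\eta_x\colon x\to y$ is invertible. Now apply Lemma~\ref{lem:invert}. The functor $j$ is the first inclusion $B\to\Gl(M)$ followed by the quotient functor.
\end{proof}

\begin{corollary}\label{cor:finite-cell}
If $T$ is a finite cell algebra, then $\Perf(T)$ has a compactification whose essential image contains the free module $T$.
\end{corollary}

\begin{proof}
We use induction on the number of generators, the case $T=k$ being clear. Suppose $T$ is obtained from $T'$ by adjoining $x_m$, with $dx_m=f$. A $T$-module is a $T'$-module together with a nullhomotopy of the action of $f$ on its underlying complex. So $\Perf(T)=\Perf(T')\langle\varphi\rangle$, where $N$ is a shift of $\Hom(T',-)\otimes T'$ and $\varphi$ is adjoint to the action of $f$.

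The functor $N$ is induced from the given compactification of $\Perf(T')$, because the free module lifts to it. Proposition~\ref{prop:cell} applies, and $j(T')=T$.
\end{proof}

\section{A criterion for compactification}\label{sect:criterion}

We now prove Theorem~\ref{thm:criterion}. The plan is to adjoin a free automorphism to every object of $A$, which produces a category that always has a compactification, and then to remove the automorphism by attaching one cell.

\subsection{Enlarging a compactification}

\begin{prop}\label{prop:enlarge}
Suppose $B$ has a compactification, and let $F\colon C_0\to B$ be a functor with $C_0\in\fS$. Then $B$ has a compactification through which $F$ factors.
\end{prop}

\begin{proof}
The functor $F^R\colon\wh B\to\wh{C_0}$ is induced from $\id_{C_0}$ by~\eqref{eq:induce}, so it is perfect. Its class may not lift to the given compactification, but the class of $M=F^R\oplus F^R[1]$ is zero. By Lemma~\ref{lem:glue}, the gluing $\Gl(M)$ has a compactification through which $\iota_{C_0}$ factors.

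An object of the ind-completion of $\Gl(M)$ consists of $x\in\wh B$, $v\in\wh{C_0}$, and two morphisms
\[
\alpha_1\colon F^Rx\to v,\qquad \alpha_2\colon F^Rx[1]\to v.
\]
Apply Lemma~\ref{lem:invert} to $\alpha_1\colon(\iota_BF)^R\to\iota_{C_0}^R$. We obtain a quotient $B_1$ of $\Gl(M)$ whose ind-completion consists of pairs
\[
(x,\ \beta\colon F^Rx[1]\to F^Rx).
\]
The image $F_1\colon C_0\to B_1$ of $\iota_{C_0}$ factors through a compactification of $B_1$, and $F_1^R(x,\beta)=F^Rx$.

Regard $\beta$ as a natural transformation $F_1^R[1]\to F_1^R$, and let $\varphi\colon F_1F_1^R[1]\to\id$ be its adjoint. The source of $\varphi$ is induced from $\id_{C_0}[1]$. So by Proposition~\ref{prop:cell}, the category $B_1\langle\varphi\rangle$ has a compactification through which $jF_1$ factors.

Finally, a nullhomotopy of $\varphi$ at $(x,\beta)$ is a nullhomotopy of $\beta$. The space of morphisms $\beta$ equipped with a nullhomotopy is contractible. Hence forgetting both gives an equivalence $B_1\langle\varphi\rangle\simeq B$. Under it, $jF_1$ has right adjoint $F^R$, and so it is $F$.
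\end{proof}

\subsection{Mapping tori}

Let $A[t^{\pm1}]=A\otimes\Perf(k[t^{\pm1}])$. Its ind-completion is the category of pairs $(a,t)$, where $a\in\wh A$ and $t$ is an automorphism of $a$.

\begin{prop}\label{prop:torus}
If $A$ is finitely presented, then $A[t^{\pm1}]$ has a compactification.
\end{prop}

\begin{proof}
Write $A=\Perf(S)$, where $S$ is a homotopy retract of a finite cell algebra $T$, and set $B=\Perf(T)$. Extension of scalars gives functors $s\colon A\to B$ and $r\colon B\to A$ with $rs\simeq\id$. Put $e=sr$, and note that $e(T)\simeq T$.

Let $V$ be the span of the generators of $T$. The diagonal bimodule of $T$ is the cone of $T\otimes V\otimes T\to T\otimes T$, and the source has a finite filtration by shifts of free bimodules. So $\id_B$ is a finite extension of shifts of $\Hom(T,-)\otimes T$. Composing with $e$, we see that the same is true of $e$. Thus $e$ is perfect, and its class is induced from the compactification of Corollary~\ref{cor:finite-cell}.

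Apply Proposition~\ref{prop:cell} to the zero transformation $e[-1]\to\id$. We find a category with a compactification whose ind-completion consists of pairs $(x,\,ex\to x)$, or equivalently $(x,\,x\to e^Rx)$. By Lemma~\ref{lem:invert}, we may further require that $x\to e^Rx=r^Rs^Rx$ be invertible.

The resulting cocomplete category is equivalent to the category of quadruples
\[
x\in\wh B,\qquad a\in\wh A,\qquad x\simeq r^Ra,\qquad a\simeq s^Rx,
\]
as one sees by eliminating $a$. If we eliminate $x$ instead, we obtain objects $a\in\wh A$ with an isomorphism $a\simeq s^Rr^Ra\simeq a$. This is the ind-completion of $A[t^{\pm1}]$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
If $q\colon C\to A$ is a compactification, then $A$ is finitely presented and $\id_A\simeq qq^R$ is induced from $\id_C$. So (1) implies (2).

Assume (2). Taking $C_0=C_1\oplus C_2$, we have a single functor $F\colon C_0\to A$ such that $[\id_A]$ is induced from $K(C_0,C_0)$. Set $B=A[t^{\pm1}]$, and let $u\colon A\to B$ be the functor with $u^R(a,t)=a$. By Propositions~\ref{prop:torus} and~\ref{prop:enlarge}, there is a compactification $q\colon C\to B$ through which $uF$ factors.

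The functor $N=uu^R$ is induced from $\id_A$, so it is perfect. Its class is induced from $K(C_0,C_0)$ along $uF$, and therefore from $K(C,C)$ along $q$. Let $\varphi\colon N\to\id$ be adjoint to the endomorphism $t-1$ of $u^R$. By Proposition~\ref{prop:cell}, the category $B\langle\varphi\rangle$ has a compactification.

An object of its ind-completion is a pair $(a,t)$ together with a homotopy from $t$ to $\id_a$. For fixed $a$, these data form a contractible space. Hence $B\langle\varphi\rangle\simeq A$.
\end{proof}

\section{Application: coherent $\D$-modules}

We verify the two conditions of Theorem~\ref{thm:criterion} for $\Dc(X)$.

\subsection{Preliminaries}

We use right $\D$-modules, and the following standard facts; see~\cite{GR} and~\cite[\S\S5--8, 10]{DG}.
\begin{enumerate}
\item[(D1)] For a stack $X$, the category $\D(X)$ depends only on $X_{\mathrm{red}}$ and is the ind-completion of $\Dc(X)$. For a scheme, $\Dc(X)$ is the bounded derived category of the abelian category of coherent $\D$-modules~\cite[\S4.7]{GR}.
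\item[(D2)] If $p$ is schematic and proper, then $p_*$ preserves coherence, is left adjoint to $p^!$, and satisfies base-change with $!$-pullbacks.
\item[(D3)] Let $i\colon Z\to X$ be a closed embedding with open complement $j\colon U\to X$. Then $i_*$ is fully faithful, $j_*$ identifies $\D(U)$ with the kernel of $i^!$, and $i^!$ and $j^!$ are jointly conservative. The abelian category of coherent $\D$-modules on $U$ is the Serre quotient of that on $X$ by that on $Z$. Hence there is an exact sequence
\[
K_0(\Dc(Z))\to K_0(\Dc(X))\to K_0(\Dc(U))\to0.
\]
\item[(D4)] If $W$ is smooth, the objects $\ind\F=\F\otimes_{\cO}\D_W$, for $\F\in\Perf(W)$, generate $\Dc(W)$. One has $\Hom(\ind\F,\M)=\Hom_{\cO}(\F,\M)$.
\item[(D5)] Verdier duality is an equivalence $\Dc(X)^{\op}\simeq\Dc(X)$. Exterior product is an equivalence $\Dc(X)\otimes\Dc(X')\simeq\Dc(X\times X')$, compatible with pushforward and with $\ind$.
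\end{enumerate}

We also use the theorem of Bergh--Lunts--Schn\"urer~\cite{BLS} that $\Perf(W)$ is geometric for every smooth proper stack $W$.

Finally, resolution of singularities can be made functorial for \'etale maps~\cite[Chapter 3]{Ko}, so it applies to stacks. For a reduced proper stack $X$ with singular locus $Z$, it provides a Cartesian square
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{Z'\ar[r]^{i'}\ar[d]_{p'}&W\ar[d]^p\\ Z\ar[r]^i&X}}
\end{equation}
Here $W$ is smooth and proper, $p$ is projective and an isomorphism over $U=X\setminus Z$, and $Z$ and $Z'$ have smaller dimension than $X$.

\subsection{Descent}

\begin{prop}\label{prop:descent}
The pushforwards in~\eqref{eq:square} induce an equivalence
\[
\Dc(W)\amalg_{\Dc(Z')}\Dc(Z)\xrightarrow{\ \sim\ }\Dc(X).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:colim}, (D1) and (D2), we must show that
\[
\rho=(p^!,i^!)\colon\D(X)\longrightarrow\D(W)\times_{\D(Z')}\D(Z)
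\]
is an equivalence. It is conservative by (D3), since restriction to $U$ factors through $p^!$. It has a left adjoint $\lambda$, which takes $(x,\,z,\,i'^!x\simeq p'^!z)$ to the pushout $y$ of
\[
p_*x\longleftarrow p_*i'_*i'^!x\simeq i_*p'_*p'^!z\longrightarrow i_*z.
\]
It suffices to show that the unit $\id\to\rho\lambda$ is invertible.

Apply $i^!$ to this diagram. The left arrow becomes the base-change isomorphism $p'_*i'^!x\to i^!p_*x$. Therefore $z\to i^!y$ is invertible.

Next consider $x\to p^!y$. Its $!$-restriction to $Z'$ is obtained by applying $p'^!$ to $z\to i^!y$, so it is invertible. Over $U$, the middle and right terms of the diagram vanish and $p$ is an isomorphism, so the restriction to $U$ is invertible too. We conclude by (D3).
\end{proof}

\subsection{Smooth proper stacks}

\begin{prop}\label{prop:smooth}
If $W$ is a smooth proper stack, then $\Dc(W)$ has a smooth compactification.
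\end{prop}

\begin{proof}
We may assume that $W$ is connected, of dimension $n$. Let $\Theta$ be its tangent sheaf. Let $R=\bigoplus_{m\ge0}R_m$ be the Rees algebra of $\D_W$, where $R_m$ is the sheaf of operators of order at most $m$. The element $\hbar=1\in R_1$ is central, and $R/\hbar R=\Sym\Theta$.

We work in the derived category of graded right $R$-modules on the \'etale site of $W$. For $\F\in\Perf(W)$ and $i\in\mathbb Z$, define three objects, each generated in degree $i$:
\[
P_i(\F)=\F\otimes_{\cO}R,\qquad Q_i(\F)=\F\otimes_{\cO}\Sym\Theta,\qquad S_i(\F)=\F.
\]
They have the following properties.
\begin{enumerate}
\item[(a)] $\Hom(P_i(\F),\M)=\Hom_{\cO}(\F,\M_i)$ for every graded module $\M$.
\item[(b)] $Q_i(\F)$ is the cone of $\hbar\colon P_{i+1}(\F)\to P_i(\F)$.
\item[(c)] By the Koszul resolution, $S_i(\F)$ is an iterated extension of the objects $Q_{i+r}(\F\otimes\wedge^r\Theta)[r]$ for $0\le r\le n$.
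\end{enumerate}
Letting $\F$ vary, form the thick subcategories
\[
\cP=\langle P_i: i\le n\rangle,\quad
C=\langle P_i:0\le i\le n\rangle,\quad
\N=\langle Q_i:i\le n-1\rangle,\quad
\cT=\langle S_i:i\le-1\rangle.
\]
By (b) and (c), we have $\cT\subset\N\subset\cP$.

\medskip
\emph{(1) The category $C$ is smooth and proper.} By (a),
\[
\Hom(P_i(\F),P_j(\G))=\Hom_{\cO}(\F,\G\otimes R_{i-j}).
\]
This vanishes for $i<j$, equals $\Hom_{\cO}(\F,\G)$ for $i=j$, and always has finite-dimensional total cohomology. So $C$ is an iterated gluing of $n+1$ copies of $\Perf(W)$ along perfect functors.

\medskip
\emph{(2) The category $\cP/\N$ is the quotient of $C$ by one object.} By (c) and descending induction on $i$, the category $\N$ is generated by $\cT$ and the images of $Q_0,\dots,Q_{n-1}$. These images lie in $C$. By (b), it follows that $\cP$ is generated by $\cT$ and $C$. By (a), we have $\Hom(C,\cT)=0$. Therefore $C\to\cP/\cT$ is an equivalence. If $\G_0$ generates $\Perf(W)$, we obtain
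\[
\cP/\N\simeq C/\langle Q_0(\G_0)\oplus\dots\oplus Q_{n-1}(\G_0)\rangle.
\]

\medskip
\emph{(3) The category $\cP/\N$ is $\Dc(W)$.} The functor $\M\mapsto\colim_{\hbar}\M_m$ takes $P_i(\F)$ to $\ind\F$ and kills $\N$. So it defines a functor $\cP/\N\to\Dc(W)$, whose image generates by (D4).

To compute morphisms in the quotient, fix $\G$ and $j\le n$, and form
\[
L=\colim\bigl(P_j(\G)\xrightarrow{\hbar}P_{j-1}(\G)\xrightarrow{\hbar}\cdots\bigr)\in\wh\cP.
\]
By (b), the cone of $P_j(\G)\to L$ lies in $\wh\N$. For $i\le n$, since $\F$ is compact in $\QC(W)$, we have
\[
\Hom(P_i(\F),L)=\colim_m\Hom_{\cO}(\F,\G\otimes R_m)=\Hom_{\cO}(\F,\G\otimes\D_W).
\]
The maps between these complexes induced by $\hbar$ are invertible, so $L$ is right orthogonal to $\N$. Thus the displayed complex computes morphisms from $P_i(\F)$ to $P_j(\G)$ in $\cP/\N$. By (D4), it is $\Hom(\ind\F,\ind\G)$. Hence the functor is fully faithful, and so it is an equivalence.
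\end{proof}

\begin{corollary}\label{cor:fp}
If $X$ is a proper stack, then $\Dc(X)$ is finitely presented.
\end{corollary}

\begin{proof}
We may assume that $X$ is reduced, and we use induction on its dimension. In~\eqref{eq:square}, the categories $\Dc(Z)$ and $\Dc(Z')$ are finitely presented by induction, and $\Dc(W)$ is so by Proposition~\ref{prop:smooth}. Their pushout is $\Dc(X)$ by Proposition~\ref{prop:descent}.
\end{proof}

\subsection{Grothendieck groups}

The next lemma is classical. We recall the argument to make clear that it applies to stacks.

\begin{lemma}\label{lem:spencer}
For a smooth stack $W$, the map $\ind\colon K_0(\Perf(W))\to K_0(\Dc(W))$ is surjective.
\end{lemma}

\begin{proof}
Let $\M$ be a coherent $\D_W$-module. It is generated by an $\cO$-coherent subsheaf, so it has a good filtration $\M_\bullet$. The Spencer complex, with terms $\M\otimes\wedge^r\Theta\otimes\D_W$, resolves $\M$. It is the increasing union of the subcomplexes $\mathrm{Sp}_m$ with terms $\M_{m-r}\otimes\wedge^r\Theta\otimes\D_W$.

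The quotient $\mathrm{Sp}_m/\mathrm{Sp}_{m-1}$ is obtained by applying $\ind$ to the degree $m$ part of the Koszul complex of $\gr\M$ over $\Sym\Theta$. This is acyclic for $m\gg0$, since $\gr\M$ is finitely generated. So $\mathrm{Sp}_m$ resolves $\M$ for $m\gg0$. Its terms are induced from coherent $\cO$-modules, which are perfect because $W$ is smooth.
\end{proof}

\begin{prop}\label{prop:K0}
Let $X$ be a proper stack. There are a smooth proper stack $V$ and a functor $F\colon\Perf(V)\to\Dc(X)$ such that both $F$ and $F\otimes F$ are surjective on $K_0$.
\end{prop}

\begin{proof}
We first construct a schematic proper map $\pi\colon V\to X$, with $V$ smooth and proper, such that for every stack $X'$ the map
\begin{equation}\label{eq:K0}
(\pi\times\id)_*\colon K_0(\Dc(V\times X'))\longrightarrow K_0(\Dc(X\times X'))
\end{equation}
is surjective. Assume that $X$ is reduced, and consider~\eqref{eq:square}. By induction on dimension, there is such a map $V_Z\to Z$. Set $V=W\amalg V_Z$.

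Given a class on $X\times X'$, extend its restriction to $U\times X'$ to a class on $W\times X'$, using (D3). After subtracting the pushforward of this extension, we have a class which vanishes on $U\times X'$. By (D3), it comes from $Z\times X'$, and hence from $V_Z\times X'$. This proves that~\eqref{eq:K0} is surjective.

Now set $F=\pi_*\circ\ind$. It is surjective on $K_0$ by Lemma~\ref{lem:spencer} and the case $X'=\operatorname{Spec}k$. By (D5) and the equivalence $\Perf(V)\otimes\Perf(V)\simeq\Perf(V\times V)$, the functor $F\otimes F$ is
\[
\Perf(V\times V)\xrightarrow{\ind}\Dc(V\times V)\longrightarrow\Dc(V\times X)\longrightarrow\Dc(X\times X).
\]
Each arrow is surjective on $K_0$, by Lemma~\ref{lem:spencer} and~\eqref{eq:K0}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\fS$ be the class of geometric categories.

Suppose first that $X$ is proper, and set $A=\Dc(X)$. It is finitely presented by Corollary~\ref{cor:fp}. Take $F\colon\Perf(V)\to A$ as in Proposition~\ref{prop:K0}. Composing $F$ with Verdier duality $A\simeq A^{\op}$ and passing to opposite categories, we obtain a functor $F_1\colon\Perf(V)^{\op}\to A$. By construction, $F_1^{\op}\otimes F$ is surjective on $K_0$. In particular, its image contains the class of the diagonal.

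The category $\Perf(V)^{\op}\simeq\Perf(V)$ is geometric. So Theorem~\ref{thm:criterion} gives a compactification $C\to A$ with $C$ geometric. By Proposition~\ref{prop:enlarge}, we may assume that $F$ factors through it. Then $K_0(C)\to K_0(A)$ is surjective.

In general, let $X$ be open in a proper stack $\overline X$, with complement $i\colon Z\to\overline X$. By Corollary~\ref{cor:fp}, the category $\Dc(Z)$ is generated by one object $g$. By (D3), we have $\Dc(X)=\Dc(\overline X)/\langle i_*g\rangle$, and the quotient functor is surjective on $K_0$. By Lemma~\ref{lem:invert}, we again obtain a compactification $C\to\Dc(X)$, with $C$ geometric, which is surjective on $K_0$.

Finally, realize $C$ as an admissible subcategory of $\Perf(Y)$, with $Y$ smooth and projective. Its orthogonal complement is generated by the projection of a generator of $\Perf(Y)$. So the projection $\Perf(Y)\to C$ is an essentially surjective quotient by one object. Hence $\Dc(X)=\Perf(Y)/\langle E\rangle$ for some $E$. The quotient functor is surjective on $K_0$, so it is essentially surjective by Thomason's theorem.
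\end{proof}

\section{Application: geometric realizations}

In this section, $\fS$ is the class of geometric categories.

\subsection{Motives}

\begin{lemma}\label{lem:geom}
Let $A$ be smooth and proper. If the class $[\id_A]$ is induced from $K(C_1,C_2)$ with $C_1,C_2$ geometric, then $A$ is geometric.
\end{lemma}

\begin{proof}
The category $A$ is finitely presented, so Theorem~\ref{thm:criterion} gives a compactification $q\colon C\to A$ with $C$ geometric. For $a\in A$, the module $q^Ra=\Hom(q(-),a)$ has finite-dimensional values, so it lies in $C$. Thus $q^R$ embeds $A$ fully faithfully in $C$. A smooth and proper full subcategory of $\Perf(Y)$ is admissible~\cite[\S3]{Or}.
\end{proof}

Recall that in the category of noncommutative Chow motives, morphisms from $A$ to $B$ form the group $K(A,B)$, and composition is composition of functors.

\begin{proof}[Proof of Theorem~\ref{thm:geometric}(1)]
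An admissible subcategory clearly gives a summand of the motive. Conversely, suppose the motive of $A$ is a summand of that of $\Perf(Y)$. Every class in $K_0$ of a triangulated category is the class of an object. So there are functors $F\colon\Perf(Y)\to A$ and $G\colon A\to\Perf(Y)$ with $[FG]=[\id_A]$.

Since both categories are smooth and proper, $G$ has a left adjoint $G'\colon\Perf(Y)\to A$. Then $FG=F\circ\id\circ G'^R$ is induced from the identity of $\Perf(Y)$. Apply Lemma~\ref{lem:geom}.
\end{proof}

\subsection{Algebras finite over their centers}

Let $X$ be a proper scheme and $\A$ a coherent $\cO_X$-algebra. The category $\Perf(X,\A)$ is the thick subcategory of complexes of right $\A$-modules generated by the objects $\F\otimes\A$, for $\F\in\Perf(X)$. It is proper. Write $G_0(X,\A)$ for the Grothendieck group of coherent right $\A$-modules.

\begin{lemma}\label{lem:orders}
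There are a smooth projective variety $W$, a map $p\colon W\to X$, and a coherent right $p^*\A$-module $\E$ with the following property. For every such pair $(X',\A')$, the functor $\N\mapsto(p\times\id)_*(\N\otimes_{\cO_W}\E)$ induces a surjection
\[
G_0(W\times X',\cO\boxtimes\A')\longrightarrow G_0(X\times X',\A\boxtimes\A').
\]
\end{lemma}

\begin{proof}
The derived tensor product is bounded because $W$ is smooth. By noetherian induction, we may assume the lemma for $\A/I$ whenever $I$ is a nonzero coherent two-sided ideal. The case $\A=0$ is trivial. Data $(W,p,\E)$ for finitely many quotients of $\A$ may be combined by taking a disjoint union.

Suppose there are nonzero ideals with $IJ=0$. Any module $\M$ is an extension of $\M/\M I$ by $\M I$, which are killed by $I$ and $J$ respectively. So we are done by induction.

Otherwise, replace $X$ by the relative spectrum of the center of $\A$, which is finite over $X$. Then $X$ is integral, $\A$ is torsion-free, and its generic fiber is central simple. So $\A$ is Azumaya over a dense smooth affine open $U\subset X$. Let $P\to U$ be the associated Severi--Brauer scheme. It carries a right module $\E_U$ over the pullback of $\A$ which is locally free over $\cO_P$ and splits that Azumaya algebra.

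Choose a smooth projective compactification $W$ of $P$ on which the map to $X$ extends to a morphism $p$. Then $p^{-1}(U)=P$, since $P\to U$ is proper. Extend $\E_U$ to a coherent $p^*\A$-module $\E$.

Let $\M$ be a coherent $\A\boxtimes\A'$-module. By Morita theory, its pullback to $P\times X'$ is $\N_U\otimes\E_U$ for a coherent $\cO\boxtimes\A'$-module $\N_U$. Extend $\N_U$ to a coherent module $\N$ on $W\times X'$. The fibers of $P\to U$ are forms of projective space, so the transform of $\N$ agrees with $\M$ over $U\times X'$.

By the localization sequence, the difference of the two classes comes from modules supported over $X\setminus U$. Such modules have finite filtrations whose quotients are killed by the ideal of $X\setminus U$. They are accounted for by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometric}(2)]
Set $A=\Perf(X,\A)$. Duality and the K\"unneth formula give
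\[
A^{\op}\simeq\Perf(X,\A^{\op}),\qquad A^{\op}\otimes A\simeq\Perf(X\times X,\A^{\op}\boxtimes\A).
\]
The categories $A$, $A^{\op}$ and $A^{\op}\otimes A$ are smooth. Over each of them, a bounded coherent complex defines a module with finite-dimensional values, and is therefore perfect. In particular,
\[
K(A,A)=G_0(X\times X,\A^{\op}\boxtimes\A).
\]

Apply Lemma~\ref{lem:orders} to $\A$ and to $\A^{\op}$. We obtain functors $\Perf(W)\to A$ and $\Perf(W')\to A^{\op}$, with $W$ and $W'$ smooth and projective. Using the surjectivity in each factor in turn, we see that their tensor product induces a surjection $K_0(\Perf(W'\times W))\to K(A,A)$. Since $\Perf(W')^{\op}\simeq\Perf(W')$, Lemma~\ref{lem:geom} applies.
\end{proof}

\end{document}
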